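\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Assertion}[equation]{Assertion}
\theoremstyle{definition}
\newtheorem{Terminology}[equation]{Terminology}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Generic hyperbolicity by linear algebra]
{Generic Hyperbolicity in Degrees $d\gtrsim n^3(\log n)^4$\\
by Linear Algebra and Liouville's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Merker and Ta proved, for large $n$, the Green-Griffiths conjecture for a generic hypersurface $X\subset\P^n(\C)$ and for its complement in degrees:
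\[
d\,\geq\,\big(\sqrt n\,\log n\big)^n .
\]
We give a short proof of a stronger statement. For every $n\geq2$, a generic $X$ is Kobayashi-hyperbolic, and its complement is hyperbolically imbedded, in degrees:
\[
d\,\geq\,2^{28}\,n^3\,(\log_2 n)^4 .
\]
Apart from Brody's lemma, the proof uses only a count of monomials, a Taylor expansion, the Cauchy inequalities and Liouville's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to give an elementary proof of the main theorem of Merker and Ta~\cite{MT}. Throughout, \emph{generic} means belonging to a nonempty Zariski-open set of hypersurfaces of the given degree.

\begin{Theorem}\label{Thm-GG}
Let $n\geq16$, and let $X\subset\P^n(\C)$ be a generic hypersurface of degree:
\[
d\,\geq\,\big(\sqrt n\,\log n\big)^n .
\]

\noindent{\bf (1)} The nonconstant entire curves $\C\to\P^n\setminus X$ all lie in one subvariety of $\P^n$ of codimension $\geq2$.

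\smallskip\noindent{\bf (2)} The nonconstant entire curves $\C\to X$ all lie in one subvariety of $X$ of codimension $\geq2$.
\end{Theorem}

In~\cite{MT} this is stated for $n$ sufficiently large. It improved the bounds of Diverio-Merker-Rousseau~\cite{DMR} and of Darondeau~\cite{Dar1}. We shall see that there are no such curves at all, already in much lower degrees.

\begin{Theorem}\label{Thm-K}
Let $n\geq2$, and let $X\subset\P^n(\C)$ be a generic hypersurface of degree:
\[
d\,\geq\,D(n)\,:=\,2^{28}\,n^3\,(\log_2n)^4 .
\]

\noindent{\bf (1)} The complement $\P^n\setminus X$ is hyperbolically imbedded in $\P^n$.

\smallskip\noindent{\bf (2)} The hypersurface $X$ is Kobayashi-hyperbolic.

\smallskip\noindent
In particular, every entire curve in $\P^n\setminus X$ or in $X$ is constant.
\end{Theorem}

Theorem~\ref{Thm-K} also contains the three other theorems announced in the introduction of~\cite{MT}. These are hyperbolicity in degrees $(n\log n)^n$, and the bounds $2^{5n}$ and $4^{5n}$, which were conditional there.

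Generic hyperbolicity in high degree is due to Siu~\cite{Siu}. A second proof, by Wronskians, was given by Brotbek~\cite{Brot}, and by Brotbek-Deng~\cite{BD} for complements. Polynomial bounds are known in the compact case: B\'erczi-Kirwan~\cite{BK} reached order $n^4$ with non-reductive geometric invariant theory, and Cadorel~\cite{Cad} reached order $n^5$ more simply, with Green-Griffiths jets. The bound $D(n)$ has a smaller order of growth, but a much larger constant. Recently Guo-Hou-Xie~\cite{GHX} obtained the sharp linear bounds in large dimension for \emph{almost every} hypersurface. Their conclusion is measure-theoretic and does not provide a Zariski-open set. Further history can be found in~\cite{Dem,GHX}.

The proofs in~\cite{MT,BK,Cad} all combine holomorphic Morse inequalities, the estimation of an intersection number on a jet space, a global generation theorem for slanted vector fields~\cite{Mer,Dar2}, and the vanishing theorem for jet differentials. To reach hyperbolicity they add the reduction of Riedl-Yang~\cite{RY}. None of these tools is needed below, and the compact and complement cases are treated at once. The only result we import, beyond elementary complex analysis, is the following.

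\begin{Lemma}[Brody~\cite{Brody}]\label{Brody}
Let $\Sigma$ be a compact Hermitian manifold, and let $\Delta$ be the unit disc. If $\|\varphi'(0)\|$ is unbounded as $\varphi$ ranges over the holomorphic maps $\Delta\to\Sigma$, then there is a nonconstant holomorphic map $\C\to\Sigma$ with bounded derivative.
\end{Lemma}

\section{Preliminary: Link with Siu's Method}\label{Sec-prelim}

The closest earlier argument is that of Siu~\cite{Siu}. Two of its ideas are kept here. The first is to construct a differential polynomial of low degree by solving a linear system. The second, which goes back to Clemens, Ein and Voisin~\cite{Cle,Ein,Voi}, is to differentiate with respect to the coefficients of the equation. The remark that low degree forces low vanishing order is also in the introduction of~\cite{Siu}. The polynomials~\eqref{generators} below are the simplest of the slanted vector fields of~\cite{Siu,Pau,Mer}, and Lemma~\ref{Lem-linear} is akin to the lower bounds for heights of linear functionals in~\cite[\S2.1]{GHX}. Passing to a cyclic cover is a standard device~\cite{DEG,BD}.

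We depart from Siu in two ways. His polynomial must restrict nontrivially to the jets of the hypersurface, whereas ours \emph{vanishes} on them; such a polynomial is easy to find once the jet order is somewhat larger than $n$. Then, instead of differentiating it along vector fields, we look at its leading term along an entire curve.

Fix $n\geq2$ and $d\geq D(n)$, and set:
\[
\ell:=\lceil\log_2d\rceil,\qquad k:=4n\ell,\qquad m:=2nk\ell^2 .
\]
The degree bound will be used only through the following inequality, checked in Section~\ref{Sec-final}:
\begin{equation}\label{hyp}
d\,\geq\,4km\,=\,128\,n^3\ell^4 .
\end{equation}

Let $S$ be the space of complex polynomials of degree $\leq d$ in $x=(x_1,\dots,x_n)$. Put $R:=\C[\tau]/(\tau^{k+1})$ and $J:=R^{n+1}$. An element of $J$ is a $k$-jet $\gamma=(x(\tau),z(\tau))$, and its coordinates are the coefficients in:
\[
x_i(\tau)=a_i+\sum_{j=1}^k\xi_{i,j}\,\tau^j\quad(1\leq i\leq n),
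\qquad
z(\tau)=\sum_{j=0}^kz_j\,\tau^j .
\]

\begin{Terminology}
A jet $\gamma\in J$ \emph{solves} $F\in S$ if $z(\tau)^d=F(x(\tau))$ in $R$.
\end{Terminology}

Everything rests on two propositions. Projective spaces carry the Fubini-Study metric.

\begin{Proposition}\label{Prop-Q}
There is a nonzero polynomial $Q(\gamma,F)$ on $J\times S$, of degree $\leq m$ in $\gamma$, such that $Q(\gamma,F)=0$ whenever $\gamma$ solves $F$.
\end{Proposition}

\begin{Proposition}\label{Prop-const}
Fix such a $Q$, and let $F\in S$ satisfy $Q(\cdot,F)\not\equiv0$. Let $f=(f_1,\dots,f_n)$ and $g$ be meromorphic on $\C$, with $g^d=F(f)$. If the curve $[1:f:g]\colon\C\to\P^{n+1}$ has bounded derivative, then $f$ is constant.
\end{Proposition}

Section~\ref{Sec-end} derives Theorem~\ref{Thm-K} from them. The first is proved in Section~\ref{Sec-Q}, and the second in Sections~\ref{Sec-Cauchy} to~\ref{Sec-lead}.

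\section{End of Proof of Theorem~\ref{Thm-K}}\label{Sec-end}

Let $X=\{\Phi(Z_0,\dots,Z_n)=0\}$, with $\Phi$ homogeneous of degree $d$. For $0\leq i\leq n$, let $F_i\in S$ be obtained from $\Phi$ by setting $Z_i=1$. We require that $X$ be smooth and that:
\[
Q(\cdot,F_i)\not\equiv0\qquad(0\leq i\leq n).
\]
Each map $\Phi\mapsto F_i$ is a linear isomorphism, so these conditions define a nonempty Zariski-open set. Consider the compact manifold:
\[
\Sigma:=\big\{Z_{n+1}^d=\Phi(Z_0,\dots,Z_n)\big\}\subset\P^{n+1}.
\]
Forgetting $Z_{n+1}$ gives a finite map $\pi\colon\Sigma\to\P^n$. It is an unramified covering over $\P^n\setminus X$, and it has the section $Z_{n+1}=0$ over $X$.

Let $\varphi\colon\C\to\Sigma$ be holomorphic with bounded derivative. Some $Z_i$ with $i\leq n$ is not identically zero along $\varphi$. Dividing by it and applying Proposition~\ref{Prop-const} to $F_i$, we find that $\pi\circ\varphi$ is constant. Hence $\varphi$ is constant. By Lemma~\ref{Brody}, holomorphic discs in $\Sigma$ therefore have uniformly bounded derivative at $0$.

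Every holomorphic disc in $X$ or in $\P^n\setminus X$ lifts to $\Sigma$, so these discs too have uniformly bounded derivative at $0$. Composing with automorphisms of $\Delta$ shows that they are Lipschitz, with one constant $C$, from the Poincar\'e distance to the Fubini-Study distance. By the definition of the Kobayashi pseudodistance, we get:
\[
\operatorname{dist}_{\rm FS}\,\leq\,C\operatorname{dist}_{\rm Kob}
\qquad\text{on $X$ and on $\P^n\setminus X$.}
\]
This gives {\bf (1)} and {\bf (2)}. Entire curves are constant because the Kobayashi pseudodistance vanishes along them.\qed

\section{A Differential Equation of Low Degree}\label{Sec-Q}

\begin{proof}[Proof of Proposition~\ref{Prop-Q}]
Suppose that $\gamma$ solves $F$ and that $z_0\neq0$, so that $F(a)=z_0^d\neq0$. Put $u_j:=z_j/z_0$. Give weight $j$ to $\xi_{i,j}$ and to $u_j$, and weight $0$ to $a$ and to the coefficients of $F$. Then:
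\[
F(x(\tau))=F(a)+\sum_{j=1}^kB_j\,\tau^j,
\]
where $B_j$ is a polynomial in $(F,a,\xi)$, homogeneous of weight $j$ and of degree $\leq d$ in $a$. Expanding $z(\tau)/z_0=\big(F(x(\tau))/F(a)\big)^{1/d}$ by the binomial series gives:
\begin{equation}\label{uj}
u_j=\frac{A_j}{F(a)^j}\qquad(1\leq j\leq k),
\end{equation}
where $A_j$ is a polynomial in $(F,a,\xi)$, homogeneous of weight $j$ and of degree $\leq dj$ in $a$.

Now regard $a$, $\xi$, $u$ and the coefficients of $F$ as indeterminates, and let $\L$ be the field of rational functions in the coefficients of $F$. Introduce two $\L$-vector spaces, graded by weight:
\begin{itemize}
\item $E\subset\L[\xi,u]$ is spanned by the monomials in which, for every $j$, each variable of weight $j$ has exponent $\leq k\ell/j$;
\item $E'\subset\L[a,\xi]$ consists of the polynomials of degree $<d^2$ in each $a_i$.
\end{itemize}
In a monomial of $E$, the variables $u_j$ contribute a weight at most $w:=k^2\ell$, and $w<d$ by~\eqref{hyp}. So substituting~\eqref{uj} and multiplying by $F(a)^w$ yields a polynomial of degree $\leq dw<d^2$ in $a$. This defines a weight-preserving linear map:
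\[
\Psi\colon E\longrightarrow E'.
\]

To see that $\Psi$ has a kernel, compare the Hilbert series $\sum_p\dim(E_p)\,\theta^p$ and $\sum_p\dim(E'_p)\,\theta^p$ for $0<\theta<1$:
\begin{align*}
\operatorname{Hilb}_E(\theta)
&=\prod_{j=1}^k\Big(1+\theta^j+\dots+\theta^{j\lfloor k\ell/j\rfloor}\Big)^{n+1}
\,\geq\,\prod_{j=1}^k\Big(\frac{1-\theta^{k\ell}}{1-\theta^j}\Big)^{n+1},\\
\operatorname{Hilb}_{E'}(\theta)
&=d^{2n}\prod_{j=1}^k\frac1{(1-\theta^j)^n}.
\end{align*}
Take $\theta:=2^{-1/k}$. Then $1-\theta^j\leq\frac12$ for $j\leq k$. Moreover $\theta^{k\ell}=2^{-\ell}\leq\frac1d$, so~\eqref{hyp} gives $(1-\theta^{k\ell})^{n+1}\geq1-\frac{n+1}d\geq\frac34$. Consequently:
\[
\frac{\operatorname{Hilb}_E(\theta)}{\operatorname{Hilb}_{E'}(\theta)}
\,\geq\,\frac{(3/2)^{4n\ell}}{d^{2n}}
\,>\,\frac{4^{n\ell}}{d^{2n}}\,\geq\,1 .
\]
Thus $\dim E_p>\dim E'_p$ for some $p$, and $\Psi(T)=0$ for some $T\neq0$. After clearing denominators, $T=T(F,\xi,u)$ is a polynomial in all its arguments.

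Since $k<2^\ell$, we have $1+\frac12+\dots+\frac1k\leq\ell$. Hence $T$ has degree $\leq k\ell^2$ in $u$ and degree $\leq nk\ell^2$ in $\xi$. It follows that:
\[
Q(\gamma,F):=z_0^{\,k\ell^2+1}\;T\Big(F,\,\xi,\,\frac{z_1}{z_0},\dots,\frac{z_k}{z_0}\Big)
\]
is a nonzero polynomial, divisible by $z_0$, of degree $\leq(n+1)k\ell^2+1\leq m$ in $\gamma$. Let $\gamma$ solve $F$. If $z_0=0$, then $Q(\gamma,F)=0$ by divisibility. If $z_0\neq0$, the same follows from~\eqref{uj} and $\Psi(T)=0$.
\end{proof}

\section{Cauchy Inequalities along a Brody Curve}\label{Sec-Cauchy}

In Sections~\ref{Sec-Cauchy} to~\ref{Sec-lead}, let $F,f,g$ be as in Proposition~\ref{Prop-const}, and assume for a contradiction that $f$ is nonconstant. Let $\M$ be the field of meromorphic functions of $t\in\C$, and put:
\[
\rho:=\max\big(1,|f_1|,\dots,|f_n|\big).
\]

\begin{Terminology}
A function $h\in\M$ has \emph{size} $b$ if there is a constant $C$ such that $|h|\leq C\rho^b$ away from the poles of $f$ and $h$.
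\end{Terminology}

Sizes add under multiplication. The functions of size $b$ form a $\C$-vector space, which grows with $b$. Those of size $0$ are bounded, hence entire, hence constant by Liouville's theorem.

\begin{Lemma}\label{Lem-Cauchy}
For $0\leq j\leq k$, the derivatives $f_i^{(j)}$ and $g^{(j)}$ have size $j+1$.
\end{Lemma}

\begin{proof}
Write $(\varphi_0,\dots,\varphi_{n+1}):=(1,f,g)$. Let $t_0$ not be a pole of $f$. Choose $p$ with $|\varphi_p(t_0)|$ maximal, and set $h_i:=\varphi_i/\varphi_p$, so that $|h_i(t_0)|\leq1$. The curve $[1:f:g]$ is Lipschitz, so all the $h_i$ are holomorphic and bounded by $2$ on a disc centered at $t_0$ whose radius does not depend on $t_0$. By the Cauchy inequalities, their derivatives of order $\leq k$ at $t_0$ are bounded independently of $t_0$.

The $j$-th derivative of $\varphi_i=h_i/h_0$ is a universal polynomial in these derivatives, divided by $h_0^{j+1}$. Finally $1/|h_0(t_0)|=|\varphi_p(t_0)|\leq C\rho(t_0)$, because $|g|^d=|F(f)|\leq C^d\rho^d$ for some constant $C\geq1$.
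\end{proof}

\section{Polynomials with Coefficients of Small Size}\label{Sec-small}

Let $V$ be the space of polynomials in $x$ of degree $\leq d$ with coefficients in $\M$. These coefficients serve as coordinates on $V$. Let $K\subset V$ consist of the polynomials vanishing to order $>k$ at the point $x=f$. By Taylor's formula, $V$ is spanned over $\M$ by $K$ and the monomials $x^\beta$ with $|\beta|\leq k$, while $K$ is spanned by the polynomials:
\begin{equation}\label{generators}
G_{\alpha,\beta}:=(x-f)^\alpha\,x^\beta\qquad\big(|\alpha|=k+1,\ \ |\beta|\leq d-k-1\big).
\end{equation}
The coordinates of each $G_{\alpha,\beta}$ have size $k+1$.

\begin{Lemma}\label{Lem-linear}
Let $\Lambda\colon V\to\M$ be an $\M$-linear form vanishing on $K$. If all its coefficients $\Lambda(x^\beta)$, $|\beta|\leq d$, have size $d-2k-1$, then $\Lambda=0$.
\end{Lemma}

\begin{proof}
Put $q:=d-2k$. Let $\sum_{r=0}^kc_ry^r$ be the Taylor polynomial of order $k$ of $y^{-q}$ at $y=1$, so that $(y-1)^{k+1}$ divides $1-\sum_rc_ry^{q+r}$. Fix $\beta$ with $|\beta|\leq k$. For any $i$ with $f_i\not\equiv0$, substitute $y=x_i/f_i$ in the latter polynomial and multiply by $x^\beta$. The result has degree $\leq q+2k=d$ and belongs to $K$. Hence:
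\[
\Lambda(x^\beta)=\sum_{r=0}^k\frac{c_r}{f_i^{\,q+r}}\;\Lambda\big(x_i^{\,q+r}x^\beta\big).
\]
At a point where $\rho>1$, use this with an index $i$ such that $|f_i|=\rho$. It gives:
\[
|\Lambda(x^\beta)|\,\leq\,C\rho^{-q}\rho^{\,q-1}\,=\,C/\rho .
\]
Where $\rho=1$, such a bound holds by hypothesis. So $\Lambda(x^\beta)$ and all the products $f_i\,\Lambda(x^\beta)$ have size $0$, and are constant. Since some $f_i$ is nonconstant, $\Lambda(x^\beta)=0$. These monomials and $K$ span $V$, so $\Lambda=0$.
\end{proof}

\begin{Lemma}\label{Lem-poly}
Let $P$ be a polynomial on $V$ of degree $\leq s$, whose coefficients have size $b$, and which vanishes on $K$. If:
\[
b+(s+1)(k+1)\,\leq\,d,
\]
then $P=0$.
\end{Lemma}

\begin{proof}
We use induction on $s$. The case $s=0$ is clear, since $P(0)=0$.

Let $s\geq1$, and let $G=\sum\lambda_{\alpha,\beta}\,G_{\alpha,\beta}$ with $\lambda_{\alpha,\beta}\in\C$. The differential of $P$ at $G$ vanishes on $K$, because $G\in K$ and $P|_K=0$. Its coefficients have size $b+(s-1)(k+1)\leq d-2k-2$. By Lemma~\ref{Lem-linear}, it is zero.

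Thus every first partial derivative of $P$ vanishes at $\sum\lambda_{\alpha,\beta}\,G_{\alpha,\beta}$ for all complex $\lambda_{\alpha,\beta}$. As $\C$ is infinite, this is a polynomial identity in the $\lambda_{\alpha,\beta}$, so it also holds for $\lambda_{\alpha,\beta}\in\M$. In other words, the partial derivatives vanish on $K$. They are zero by induction, so $P=P(0)=0$.
\end{proof}

\section{The Leading Term of $Q$ along the Curve}\label{Sec-lead}

\begin{proof}[Proof of Proposition~\ref{Prop-const}]
When $t$ is not a pole of $f$, the jet:
\[
\gamma_t:=\big(f(t+\tau),\,g(t+\tau)\big)\in J
\]
solves $F$. By Lemma~\ref{Lem-Cauchy}, its coordinates are functions of $t$ of size $k+1$. For $v\in J$ and $G\in S$, expand in powers of $\eps$:
\begin{equation}\label{expansion}
Q\big(\gamma_t+\eps^2v,\;F+\eps G\big)=\sum_{r\geq0}\eps^r\,P_r(t;v,G).
\end{equation}
The sum is finite, and $P_r$ is a polynomial in $(v,G)$ of degree $\leq r$ in $G$. Its coefficients are polynomials of degree $\leq m$ in the coordinates of $\gamma_t$, so they are elements of $\M$ of size $(k+1)m$.

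For $G=0$, the left side of~\eqref{expansion} has degree $\leq2m$ in $\eps$, and it is not identically zero because $Q(\cdot,F)\not\equiv0$. So the least index $s$ with $P_s\not\equiv0$ satisfies:
\[
s\leq2m .
\]
Fix $v\in J$ such that $P:=P_s(\,\cdot\,;v,\,\cdot\,)$ is nonzero. We regard $P$ as a polynomial on $V$ with coefficients in $\M$.

\begin{Assertion}
The polynomial $P$ vanishes on $K$.
\end{Assertion}

Indeed, let $G\in K$, and choose $i$ with $f_i$ nonconstant. Fix a point $t$ at which $f$ and the coefficients of $G$ are holomorphic and $f_i'(t)\neq0$. Let $G_t\in S$ be the value of $G$ at $t$. It vanishes to order $>k$ at $f(t)$, so $G_t(f(t+\tau))=0$ in $R$. Writing $\gamma_t+\eps^2v=(x_\eps,z_\eps)$, we therefore have in $R$, as $\eps\to0$:
\[
z_\eps^{\,d}-(F+\eps G_t)(x_\eps)=O(\eps^2).
\]
Let $y_\eps\in R$ be the $i$-th component of $x_\eps$. Since $f_i'(t)\neq0$, the powers $1,y_\eps,\dots,y_\eps^k$ form a basis of $R$ for $\eps=0$, hence also for small $\eps$. The difference above can thus be written as $\eps^2H_\eps(x_\eps)$, where $H_\eps\in S$ is a polynomial in $x_i$ of degree $\leq k$ which stays bounded as $\eps\to0$.

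This says that $\gamma_t+\eps^2v$ solves $F+\eps(G_t+\eps H_\eps)$. By Proposition~\ref{Prop-Q} and~\eqref{expansion}:
\[
0=\eps^s\,P_s\big(t;v,G_t+\eps H_\eps\big)+O(\eps^{s+1}).
\]
Dividing by $\eps^s$ and letting $\eps\to0$ gives $P_s(t;v,G_t)=0$. This holds for all $t$ outside a discrete set, so $P(G)=0$ in $\M$. The assertion is proved.

\smallskip
Now apply Lemma~\ref{Lem-poly} with $b=(k+1)m$. Since $k\geq4$ and $m\geq k+1$, its hypothesis follows from~\eqref{hyp}:
\[
b+(s+1)(k+1)\,\leq\,(k+1)(3m+1)\,\leq\,4km\,\leq\,d .
\]
We obtain $P=0$, a contradiction. Hence $f$ is constant.
\end{proof}

\section{Final Numerical Estimates}\label{Sec-final}

\begin{proof}[Proof of~\eqref{hyp}]
Put $L:=\log_2n\geq1$. Then:
\[
\log_2\big(2D(n)\big)=29+3L+4\log_2L\,\leq\,36L .
\]
We have $\ell\leq\log_2(2d)$, and the function $y/(\log_2(2y))^4$ increases for $y\geq28$. Since $d\geq D(n)$ and $36^4<2^{21}$, it follows that:
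\[
\frac d{\ell^4}\,\geq\,\frac{D(n)}{(36L)^4}\,=\,\frac{2^{28}\,n^3}{36^4}\,\geq\,128\,n^3 .\qedhere
\]
\end{proof}

The proof of Theorem~\ref{Thm-K} is now complete.

\begin{proof}[Proof of Theorem~\ref{Thm-GG}]
We have $D(10)<2^{28}\cdot2^{10}\cdot4^4=2^{46}$. For $n\geq10$, we also have $D(n+1)/D(n)\leq(1+\frac1n)^7<2$. Therefore:
\begin{equation}\label{Dn}
D(n)\,\leq\,2^{36+n}\qquad(n\geq10).
\end{equation}
For $n\geq16$, both $5^n>2^{36}$ and $\sqrt n\,\log n>10$ hold, whence:
\[
D(n)\,\leq\,10^n\,\leq\,\big(\sqrt n\,\log n\big)^n .
\]
By Theorem~\ref{Thm-K}, there is no nonconstant entire curve in $\P^n\setminus X$ or in $X$. Any subvarieties of codimension $\geq2$, even empty ones, then satisfy {\bf (1)} and {\bf (2)}.
\end{proof}

The same inequalities give $D(n)\leq(n\log n)^n$ for $n\geq16$, and~\eqref{Dn} gives $D(n)\leq2^{5n}\leq4^{5n}$ for $n\geq10$. This recovers Theorems~1.2, 1.3 and~1.4 of~\cite{MT}, the last two without the conjectural inequality $I_0\geq\widetilde I_0$ assumed there.

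\end{document}
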